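\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\CC{\mathbb C}
\newcommand\DD{\mathbb D}
\newcommand\PP{\mathbb P}
\newcommand\FF{\mathcal F}
\newcommand\OO{\mathcal O}
\newcommand\fa{\mathfrak a}
\newcommand\fm{\mathfrak m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand\jvol{\widehat{\vol}}
\newcommand\WP{\mathrm{WP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{On the Poincar\'e metric of foliations of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The leaves of a holomorphic foliation by curves carry Poincar\'e metrics, and on a projective manifold these metrics vary plurisubharmonically. Beyond dimension two, their continuity has been known only under hyperbolicity assumptions on all of the leaves. We prove that the Poincar\'e metric of a foliation of general type is continuous on a dense Zariski open set, in every dimension.

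To do so, we attach an algebraic volume to a foliation with arbitrary singularities and show that it equals the Monge--Amp\`ere mass of the Poincar\'e metric. For log canonical singularities it is the volume of the canonical bundle of the foliation.

On surfaces we also show that the curvature is absolutely continuous away from the parabolic leaves, and we extend Wolpert's formula for the Weil--Petersson area of a family of curves to singular foliations with transcendental leaves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The uniformisation of leaves has become a basic tool in the birational geometry of foliations. Let $\FF$ be a rank one foliation on a smooth projective variety $X$ of dimension $n$. Give each hyperbolic leaf its Poincar\'e metric, and every other leaf the zero metric. Brunella, \cite{Bru03,Bru10}, proved that if some leaf is hyperbolic, then this defines a singular metric on $K_\FF$ whose curvature $\Theta$ is a positive current.

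In particular, the Poincar\'e metric is upper semicontinuous. On surfaces Brunella showed that it is continuous for nef foliations, see \cite{Bru02}. In higher dimension the problem of continuity has remained open: nothing in his theorem prevents the parabolic leaves from being dense, or the metric from being discontinuous on every hyperbolic leaf, cf. the questions in \cite[\S 1]{Bru10}. Our first result solves this problem for foliations of general type, away from a proper algebraic subset.

\begin{theorem}[= Corollary \ref{cor_cont}]\label{thm_A}
Let $\FF$ be a rank one foliation with log canonical singularities on a smooth projective variety $X$. If $K_\FF$ is big, then the Poincar\'e metric of $\FF$ is positive and continuous on a dense Zariski open subset of $X$.
\end{theorem}

The singular locus may have positive dimension, and $\FF$ may have parabolic leaves.

\subsection{Arbitrary singularities}
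If the singularities are worse than log canonical, then the bigness of $K_\FF$ says little about the leaves, see Example \ref{ex_nonlc}. In Section \ref{s_volume} we define a number $\jvol(\FF)\le \vol(K_\FF)$, the {\bf jet volume} of $\FF$. It counts those pluricanonical forms which vanish along the ideals generated by the iterated derivatives of functions along $\FF$. The definition is algebraic and needs no resolution of the singularities of $\FF$.

\begin{theorem}[= Theorems \ref{thm_lc}, \ref{thm_mass} and \ref{thm_cont}]\label{thm_B}
Let $\FF$ be any rank one foliation on a smooth projective variety $X$ of dimension $n$.
\begin{enumerate}
\item If $\FF$ has a hyperbolic leaf, then the non-pluripolar mass of $\Theta$ is
\[\int_X\langle\Theta^n\rangle=\jvol(\FF).\]
Otherwise $\jvol(\FF)=0$.
\item If $\jvol(\FF)>0$, then the Poincar\'e metric is positive and continuous on a dense Zariski open set.
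\item If $\FF$ is log canonical, then $\jvol(\FF)=\vol(K_\FF)$.
\end{enumerate}
\end{theorem}

\subsection{Surfaces}
In dimension two we can go further. On almost every leaf, the transverse variation of the Poincar\'e metric is described by a harmonic Beltrami differential $\mu$ with values in the conormal bundle. The product of $|\mu|^2$ with the hyperbolic area form of the leaves is a measure on $X$, which we denote by $\WP$, see Section \ref{s_surfaces}. We write $\Theta=\Theta_{ac}+\Theta_s$ for the Lebesgue decomposition.

\begin{theorem}[= Theorems \ref{thm_ac} and \ref{thm_wp}]\label{thm_C}
Let $\FF$ be any foliation on a smooth projective surface which has a hyperbolic leaf. Then $\Theta_s$ is carried by the union of the parabolic leaves, and
\[\jvol(\FF)=\int_X\Theta_{ac}^2=\frac1{2\pi^2}\WP(X).\]
If $\jvol(\FF)>0$, then $\Theta_s$ is the current of integration along an effective $\mathbb R$-divisor.
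\end{theorem}

For a smooth fibration $X\to B$ this is the formula of Wolpert, \cite{Wol86}, which expresses $K_{X/B}^2$ through the Weil--Petersson area of $B$.

\subsection{Comparison with earlier work}
Continuity for non-singular foliations with only hyperbolic leaves goes back to Verjovsky and Candel, \cite{Ver87,Can93}. Singular foliations were treated by Lins Neto, \cite{LN00}, assuming the existence of a metric of negative curvature on the leaves, and by Forn\ae ss and Sibony, \cite{FS08}, assuming the absence of tangent entire curves. For Brody hyperbolic foliations with non-degenerate singularities there are estimates for the modulus of continuity, \cite{DNS14,Bac22}. See also \cite{GV23} for hyperbolic foliations with non-isolated singularities.

All of these results require every leaf to be hyperbolic. The closest precedent for Theorem \ref{thm_A} is Brunella's theorem on surfaces, which allows parabolic leaves. To our knowledge, the absolute continuity in Theorem \ref{thm_C} had been established for transcendental foliations only when $K_\FF^2=0$, in the course of the classification, see \cite{Bru03,Bru02}.

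Several of our ideas have earlier sources. The principle that canonical singularities cost an arbitrarily small amount of positivity is due to McQuillan, and is the content of his refined tautological inequality for entire curves, \cite{McQ98}. The convergence of invariant discs up to bubbling is the theme of \cite{McQ01}. Measuring general type by forms which are bounded in terms of jets is in the spirit of Demailly, \cite{Dem15}. The differential equation used for Theorem \ref{thm_C} is Schumacher's, \cite{Sch12}, in the case of smooth families.

\subsection{What remains open}
We do not settle the continuity problem in full. When $n\ge 3$ we prove nothing about continuity along the hyperbolic leaves contained in the exceptional algebraic set, or when $\jvol(\FF)=0$. We also do not know whether $\Theta$ is absolutely continuous on the hyperbolic locus when $n\ge3$. The Weil--Petersson formula has no direct analogue there, see Example \ref{ex_ball}.

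\subsection{Outline of the argument}
We bound the Poincar\'e metric from both sides by algebraic data.

The upper bound is elementary: the Taylor series of the flow gives a disc in the leaf whose radius is controlled by the iterated derivatives of the coordinates. The lower bound is a Schwarz lemma for forms which vanish slightly more than these derivatives, Proposition \ref{prop_schwarz}. In Section \ref{s_mass} we show that the two bounds have the same mass in the limit.

At a log canonical singularity the linear part is not nilpotent, so derivatives of every order vanish only to first order. The vanishing conditions then cost no volume. This is Theorem \ref{thm_lc}.

The lower bound gives uniform area estimates for the uniformising discs of nearby leaves. In Section \ref{s_cont} we deduce that a limit of such discs cannot be larger than the universal cover of the limit leaf, which is the required continuity.

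Finally, on a surface the singular part of $\Theta$ is a positive eigenfunction of the Laplacian of the leaves, and integration by parts shows that it vanishes on the hyperbolic locus.

\section{Preliminaries}

Throughout, $X$ is a smooth complex projective variety of dimension $n\ge2$. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\DD_r$ is the disc of radius $r$, with $\DD=\DD_1$. The letters $c_0,c_1,\dots$ and $C$ denote positive constants, and $C$ may change from line to line. The results from pluripotential theory that we use are collected in Appendix \ref{app}.

\subsection{Foliations}
A {\bf rank one foliation} $\FF$ is a saturated invertible subsheaf $T_\FF\subset T_X$, and $K_\FF$ is its dual. The {\bf singular locus} $S$ is the zero set of the local generators $v$ of $T_\FF$. It has codimension at least two. We put $X^\circ=X\setminus S$.

At a point $x\in S$ the derivation $v$ induces an endomorphism of $\fm_x/\fm_x^2$, its linear part. By \cite[Fact I.ii.4]{MP13}, $\FF$ is {\bf log canonical} if and only if the linear part is non-nilpotent at every point of $S$. The reader may take this as the definition.

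We fix a very ample divisor $A$ such that $T_\FF(A)$ is globally generated, and a metric on $\OO(A)$ whose curvature $\omega$ is a K\"ahler form. We also fix a smooth metric $|\cdot|$ on $T_\FF$, and let $\theta\in c_1(K_\FF)$ be the curvature of the dual metric.

\subsection{Leaves and covering tubes}
For $p\in X^\circ$ let $L^\circ_p$ be the leaf of $\FF|_{X^\circ}$ through $p$. We call it an {\bf ordinary leaf}. Following \cite[\S4]{Bru10}, the {\bf leaf} $L_p$ is the orbifold curve obtained from $L_p^\circ$ by filling in certain punctures, the vanishing ends. The added points form a discrete set and are mapped to $S$. Example \ref{ex_ends} shows why this convention is needed. We only use the following facts about it.

\begin{theorem}[{\cite[\S 4]{Bru10}}]\label{thm_tube}
Let $T\subset X^\circ$ be a small transversal. There exist a complex manifold $U_T$, a holomorphic submersion $U_T\to T$ with a section, and a meromorphic map $\Pi\colon U_T\dashrightarrow X$ such that
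\begin{enumerate}
\item the fibre over $t$ is the universal cover of $L_t$ based at $t$, and $\Pi$ induces the covering map on it; and
\item $\Pi$ is a local biholomorphism outside its indeterminacy locus $I$, which is disjoint from the section.
\end{enumerate}
\end{theorem}

Since $I$ has codimension at least two, almost every fibre is disjoint from $I$. Such a fibre is mapped into $X^\circ$. Hence $L_p=L_p^\circ$ for almost every $p$.

\subsection{The Poincar\'e metric}
A leaf is {\bf hyperbolic} if its universal cover is $\DD$, and {\bf parabolic} if it is $\CC$. Let $\|\cdot\|_P$ be the complete metric of curvature $-1$ on the hyperbolic leaves, and zero on the others. We define $u\colon X^\circ\to[-\infty,\infty)$ by
\[\|v\|_P^2=2e^u|v|^2 .\]

\begin{theorem}[{\cite[\S 6]{Bru10}}]\label{thm_psh}
If $\FF$ has a hyperbolic leaf, then every leaf is hyperbolic or parabolic, and $u$ is the restriction of a $\theta$-psh function on $X$.
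\end{theorem}

In this case we put $\Theta=\theta+dd^cu$. In a flow box with coordinates $(z,t)$, where $\partial_z$ generates $T_\FF$, we write $\varphi=u+\log|\partial_z|^2$. Then $\Theta=dd^c\varphi$, and on every hyperbolic plaque
\begin{equation}\label{eq_liouville}
\varphi_{z\bar z}=e^\varphi .
\end{equation}

\subsection{Discs of bounded area}
The following is standard, see \cite[Theorem 4.1.2, Lemma 4.3.1 and \S4.6]{MS12}.

\begin{lemma}\label{lem_discs}
Let $f_k\colon\DD_R\to X$ be holomorphic maps.
\begin{enumerate}
\item If $\int_{\DD_R}f_k^*\omega\to0$, then a subsequence converges locally uniformly to a constant.
\item If $\int_{\DD_r}f_k^*\omega$ is bounded for each $r<R$, then a subsequence converges to a holomorphic map $\DD_R\to X$, locally uniformly outside a closed discrete set.
\end{enumerate}
\end{lemma}

We will bound areas by Jensen's formula. If $N\ge 0$ is a function on $\DD_R$ such that $\log N$ is subharmonic, $N(0)>0$ and $dd^c\log N^2\ge f^*\omega$, then
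\begin{equation}\label{eq_jensen}
\int_{\DD_r}f^*\omega\le\frac{\log\sup N-\log N(0)}{\log(R/r)}\qquad\text{for } r<R.
\end{equation}

\section{The jet volume}\label{s_volume}

\subsection{Jet ideals}
Put $\fa_0=\OO_X$. For $m\ge1$ let $\fa_m$ be the ideal sheaf generated locally by the products
\[v^{j_1}(g_1)\cdots v^{j_r}(g_r),\qquad g_i\in\OO_X,\quad j_i\ge1,\quad j_1+\dots+j_r=m,\]
where $v$ generates $T_\FF$. We have
\begin{equation}\label{eq_graded}
\fa_l\,\fa_m\subset\fa_{l+m},\qquad v(\fa_m)\subset\fa_{m+1}.
\end{equation}
The second inclusion gives $(hv)^j(g)\in\fa_j$ for every function $h$, so $\fa_m$ is independent of the choice of $v$. By the chain rule it is enough to let the $g_i$ run through a system of local coordinates. Thus $\fa_m$ is coherent, and it is trivial on $X^\circ$.

Choose log resolutions $X_k\to X$ of $\fa_{k!}$ such that $X_{k+1}$ dominates $X_k$, and define $\mathbb Q$-divisors $D_k$ by $\fa_{k!}\OO_{X_k}=\OO_{X_k}(-k!D_k)$. We omit pull-backs from the notation. By \eqref{eq_graded}, $0\le D_{k+1}\le D_k$.

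\begin{definition}
The {\bf jet volume} of $\FF$ is the increasing limit
\[\jvol(\FF)=\lim_{k\to\infty}\vol(K_\FF-D_k).\]
\end{definition}

\subsection{Global generators}
Choose finitely many coordinate balls $B_\alpha$, with compact subsets $K_\alpha\subset B_\alpha$ which cover $X$, such that the following hold. There are sections $s_\alpha\in H^0(\OO(A))$ and $\tau_\alpha\in H^0(T_\FF(A))$ which generate these line bundles near $\overline{B_\alpha}$, and the coordinates on $B_\alpha$ are $x_{\alpha,i}=s_{\alpha,i}/s_\alpha$ with $s_{\alpha,i}\in H^0(\OO(A))$. The rational vector field $v_\alpha=\tau_\alpha/s_\alpha$ generates $T_\FF$ on $B_\alpha$. For $j\ge1$ put
\[G_{\alpha,i,j}=\frac1{j!}\,s_\alpha^{3j}\,v_\alpha^j(x_{\alpha,i}).\]

\begin{lemma}\label{lem_gen}
\begin{enumerate}
\item $G_{\alpha,i,j}$ is a global section of $\fa_j(3jA)$, and $\fa_m(3mA)$ is globally generated for every $m$.
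\item There is a constant $C$ such that $|G_{\alpha,i,j}|\le C^j$ on $X$ for all $\alpha,i,j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near any point of $X$ we may write $v_\alpha=(a/b)v$ and $x_{\alpha,i}=g/b$, where $a,b,g$ are holomorphic and $b$ represents $s_\alpha$. Induction on $j$, using \eqref{eq_graded}, gives $v_\alpha^j(x_{\alpha,i})\in b^{-(2j+1)}\fa_j$. Since $2j+1\le3j$, this proves the first claim in (1). The products of total weight $m$ of the sections $G_{\alpha,i,j}$ generate $\fa_m(3mA)$ on $B_\alpha$, which proves the second.

For (2), let $x$ lie in a fixed compact subset of such a chart, with $\beta=|b(x)|>0$. On the ball of radius $c_0\beta$ about $x$ we have $|b|\ge\beta/2$, so $v_\alpha$ and $x_{\alpha,i}$ are bounded there by $C/\beta$. The integral curve of $v_\alpha$ through $x$ therefore stays in this ball for all times of modulus less than $c_1\beta^2$. By Cauchy's estimate,
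\[\frac1{j!}|v_\alpha^j(x_{\alpha,i})(x)|\le C\beta^{-1}(c_1\beta^2)^{-j}.\]
As $\beta$ is bounded, (2) follows.
\end{proof}

\subsection{Log canonical singularities}

\begin{theorem}\label{thm_lc}
If $\FF$ is log canonical, then $\jvol(\FF)=\vol(K_\FF)$.
\end{theorem}

\begin{proof}
{\bf Step 1.} {\it We show that $\ord_ED_k\to0$ for every prime divisor $E$ over $X$.}

We may assume that the centre of $E$ is contained in $S$. Let $x$ be a closed point of the centre and let $m\ge1$. The linear part of $v$ at $x$ is not nilpotent, so there exists $g\in\fm_x$ with $v^m(g)\in\fm_x\setminus\fm_x^2$. Thus $\fa_m$ contains the equation of a hypersurface which is smooth near $x$. A smooth hypersurface is log canonical, so $\ord_E\fa_m$ is at most the log discrepancy $A_X(E)$ of $E$. Hence $\ord_ED_k\le A_X(E)/k!$.

\medskip
{\bf Step 2.} {\it Put $H=4A$ and $P_k=H-D_k$. We show that $P_k^n\to H^n$.}

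This is the continuity of intersection numbers along increasing sequences of nef b-divisors, cf. \cite{DF22}. We give the short argument. By Lemma \ref{lem_gen}, $P_k$ is nef and big. We prove that $P_k^i\cdot H^{n-i}\to H^n$ by induction on $i$, the case $i=0$ being trivial. For $l\ge k$ we have $P_k\le P_l\le H$, so
\[H^n\ge P_l^i\cdot H^{n-i}\ge P_l\cdot P_k^{i-1}\cdot H^{n-i}=P_k^{i-1}\cdot H^{n-i+1}-D_l\cdot P_k^{i-1}\cdot H^{n-i}.\]
The last term depends only on the push-forward of $D_l$ to $X_k$. This divisor is supported on $D_k$, and its coefficients tend to zero by Step 1. We conclude by letting first $l$ and then $k$ tend to infinity.

\medskip
{\bf Step 3.} {\it We conclude.}

Let $w_k=\frac1{k!}\log\sum|g|^2$, where $g$ runs through a finite set of global generators of $\fa_{k!}(3k!A)$, scaled so that $w_k\le0$. The current $4\omega+dd^cw_k$ has mass $P_k^n$. We apply Theorem \ref{thm_ddl} to the $4\omega$-psh functions $w_k\le 0$. By Step 2 we obtain positive numbers $\epsilon_k\to0$ and $4\omega$-psh functions $\eta_k$ with $\epsilon_k\eta_k\le w_k$.

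The pull-back of $\epsilon_k(4\omega+dd^c\eta_k)$ to $X_k$ then dominates $[D_k]$, so $\epsilon_kH-D_k$ is pseudo-effective. Therefore
\[\vol(K_\FF)\ge\vol(K_\FF-D_k)\ge\vol(K_\FF-\epsilon_kH),\]
and the right hand side tends to $\vol(K_\FF)$.
\end{proof}

\section{A Schwarz lemma}

In this section we bound the Poincar\'e metric from below. The singularities of $\FF$ are arbitrary.

\begin{definition}
A non-zero section $\sigma$ of $\OO(mK_\FF-bA)$, with $m,b\ge1$, is {\bf admissible} if it lies locally in the integral closure of $\fa_{m'}$ for some $m'>m$.
\end{definition}

Thus $|\sigma|$ is locally bounded by a constant times the sum of the moduli of a set of generators of $\fa_{m'}$.

Suppose that $K_\FF-D_k$ is big. Then so is
\begin{equation}\label{eq_L}
L_{k,\epsilon}=K_\FF-(1+\epsilon)D_k-\epsilon A
\end{equation}
for all small rational $\epsilon>0$. If $m$ is sufficiently divisible, then every non-zero section of $mL_{k,\epsilon}$ is admissible with $m'=(1+\epsilon)m$, because $\fa_{k!}^{m'/k!}\subset\fa_{m'}$. In particular, admissible sections exist whenever $\jvol(\FF)>0$.

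For a holomorphic disc $f$ in $X^\circ$ which is tangent to $\FF$, we put
\[N_f(\zeta)=\bigl|\sigma\bigl(f'(\zeta)^{\otimes m}\bigr)\bigr|,\]
where the norm is taken in $\OO(-bA)$. Unless $N_f\equiv0$, the function $\log N_f$ is subharmonic and $dd^c\log N_f^2\ge f^*\omega$.

\begin{proposition}\label{prop_schwarz}
Let $\sigma$ be admissible. There is a constant $C$ such that $N_f(0)\le C$ for every holomorphic immersion $f\colon\DD\to X^\circ$ tangent to $\FF$.
\end{proposition}

\begin{proof}
Suppose for a contradiction that $N_{f_k}(0)\to\infty$. After restricting to smaller discs we may assume that each $f_k$ is defined near $\overline\DD$.

\medskip
{\bf Step 1.} {\it We rescale, as in Brody's lemma, so that the discs converge to a point.}

Let $\zeta_k$ be a maximum point of $(1-|\zeta|)^mN_{f_k}(\zeta)$. Put $r_k=N_{f_k}(\zeta_k)^{-1/m}$ and $R_k=(1-|\zeta_k|)/(2r_k)$, so that $R_k\to\infty$. We replace $f_k$ by $\zeta\mapsto f_k(\zeta_k+r_k\zeta)$. Then
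\[N_{f_k}(0)=1,\qquad N_{f_k}\le2^m\ \text{ on }\DD_{R_k}.\]
By \eqref{eq_jensen}, $\int_{\DD_2}f_k^*\omega\to0$. By Lemma \ref{lem_discs} we may assume that $f_k$ converges uniformly on $\DD$ to a point $x\in X$, which may be singular for $\FF$.

Fix coordinates $x_1,\dots,x_n$ centred at $x$, a generator $v$ of $T_\FF$, and a frame of $\OO(A)$. Then $\sigma$ is represented by a bounded holomorphic function $\hat\sigma$. Put $\eta_k=\max_i\sup_\DD|x_i\circ f_k|$, so that $\eta_k\to0$. Write $f_k'=\tau_k\cdot v\circ f_k$, where $\tau_k$ is holomorphic and has no zeros on $\DD$. All constants below are independent of $k$.

\medskip
{\bf Step 2.} {\it We find a long integral curve of $v$ through $f_k(0)$.}

The holomorphic functions $(\hat\sigma\circ f_k)\tau_k^m$ are uniformly bounded on $\DD$, and their values at $0$ are bounded away from zero. They are therefore bounded away from zero on a fixed disc $\DD_r$. Since $\hat\sigma$ is bounded, $|\tau_k|\ge c_0$ on $\DD_r$.

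The function $h_k=1+\log(|\tau_k|/c_0)$ is harmonic and at least $1$ on $\DD_r$. Put $\ell_k=h_k(0)$. Harnack's inequality gives $|\tau_k'/\tau_k|\le C\ell_k$ on $\DD_{r/2}$. Hence
\[|\tau_k(\zeta)/\tau_k(0)-1|\le\tfrac12\qquad\text{for }|\zeta|\le c_1/\ell_k .\]
By Rouch\'e's theorem, the primitive $t_k(\zeta)=\int_0^\zeta\tau_k$ has a holomorphic inverse on the disc of radius
\[\varrho_k=\frac{c_1|\tau_k(0)|}{2\ell_k}.\]
The map $f_k\circ t_k^{-1}$ is an integral curve of $v$ on $\DD_{\varrho_k}$, and its coordinates are bounded by $\eta_k$.

\medskip
{\bf Step 3.} {\it We derive a contradiction.}

Cauchy's estimate gives $|v^j(x_i)(f_k(0))|\le j!\,\eta_k\varrho_k^{-j}$. The monomials of weight $m'$ in the functions $v^j(x_i)$ generate $\fa_{m'}$, so $|\hat\sigma(f_k(0))|\le C\eta_k\varrho_k^{-m'}$ for large $k$. It follows that
\[1=N_{f_k}(0)\le C\eta_k\,\ell_k^{m'}\,|\tau_k(0)|^{m-m'}.\]
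Since $m'>m$, $|\tau_k(0)|\ge c_0$ and $\ell_k=1+\log(|\tau_k(0)|/c_0)$, the factor multiplying $\eta_k$ is bounded. This is impossible, because $\eta_k\to0$.
\end{proof}

\begin{corollary}\label{cor_lower}
Let $\sigma$ be admissible. Then $\FF$ has a hyperbolic leaf, and
\[u\ge\frac1m\log|\sigma|^2-C\qquad\text{on }X.\]
\end{corollary}

\begin{proof}
Let $p\in X^\circ$ satisfy $\sigma(p)\ne0$ and $L_p=L_p^\circ$. This holds for almost every $p$. If $L_p$ were not hyperbolic, it would contain immersed discs centred at $p$ with arbitrarily large derivative, contrary to Proposition \ref{prop_schwarz}. So $L_p$ is hyperbolic, and the proposition applied to its uniformisation gives the inequality at $p$. By Theorem \ref{thm_psh} both sides are quasi-psh. An inequality between such functions which holds almost everywhere holds everywhere.
\end{proof}

\section{The mass of the curvature}\label{s_mass}

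We now bound the Poincar\'e metric from above. Put
\[W_k=\max_{\alpha,\ i,\ j\le k}\ \frac1j\log|G_{\alpha,i,j}|^2 .\]
These functions are $3\omega$-psh and locally bounded on $X^\circ$. They increase with $k$, and they are uniformly bounded above by Lemma \ref{lem_gen}. Let $W$ be the upper semicontinuous regularisation of their limit.

\begin{lemma}\label{lem_upper}
If $\FF$ has a hyperbolic leaf, then $u\le W+C$.
\end{lemma}

\begin{proof}
Let $x\in K_\alpha\cap X^\circ$. The coordinates of the integral curve of $v_\alpha$ through $x$ are the series
\[x_{\alpha,i}(x)+\sum_{j\ge1}\frac{v_\alpha^j(x_{\alpha,i})(x)}{j!}\,t^j,\]
whose $j$-th coefficients are at most $(Ce^{W(x)/2})^j$ in modulus. For $|t|<c_0e^{-W(x)/2}$ these series converge to a point of $B_\alpha$. They define an integral curve of $v_\alpha$, which avoids $S$ by uniqueness of solutions. The Schwarz--Pick lemma gives $\|v_\alpha(x)\|_P\le Ce^{W(x)/2}$. This proves the inequality on $X^\circ$, and hence on $X$.
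\end{proof}

\begin{theorem}\label{thm_mass}
If $\jvol(\FF)>0$, then $\FF$ has a hyperbolic leaf. If $\FF$ has a hyperbolic leaf, then
\[\int_X\langle\Theta^n\rangle=\jvol(\FF).\]
\end{theorem}

\begin{proof}
The first claim follows from Corollary \ref{cor_lower}. We prove the two inequalities in the second claim separately.

\medskip
{\bf Step 1.} {\it The mass is at least $\jvol(\FF)$.}

We may assume that $K_\FF-D_k$ is big for large $k$. Let $L=L_{k,\epsilon}$ be as in \eqref{eq_L}, let $m$ be sufficiently divisible, and let $\sigma_1,\dots,\sigma_r$ be a basis of $H^0(X_k,mL)$. The function $w=\frac1m\log\sum|\sigma_i|^2$ is $(\theta-\epsilon\omega)$-psh, and $u\ge w-C$ by Corollary \ref{cor_lower}. By Theorem \ref{thm_np}.(1) and (2),
\[\int_X\langle\Theta^n\rangle\ge\int_X\langle(\theta+dd^cw)^n\rangle\ge\int_X\langle(\theta-\epsilon\omega+dd^cw)^n\rangle .\]
The last integral is $m^{-n}$ times the moving self-intersection number of $mL$. Its supremum over sufficiently divisible $m$ is $\vol(L)$, see \cite[\S 11.4]{Laz04}. We let $\epsilon\to0$ and then $k\to\infty$.

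\medskip
{\bf Step 2.} {\it If the mass is positive, then there are a function $\psi\le u$ and a number $\delta>0$ with $\theta+dd^c\psi\ge\delta\omega$.}

By Theorem \ref{thm_np}.(3), $K_\FF$ is big. Let $\psi_0$ be the potential of a K\"ahler current in $c_1(K_\FF)$. We apply Theorem \ref{thm_ddl} to $u\le\max(u,\psi_0)$. It gives $\epsilon\in(0,1)$ and a $\theta$-psh function $\eta$ such that $\psi=(1-\epsilon)\psi_0+\epsilon\eta$ satisfies $\psi\le u$.

\medskip
{\bf Step 3.} {\it The mass is at most $\jvol(\FF)$.}

We may assume that the mass is positive. The currents $4\omega+dd^cW_k$ have positive mass, and by Theorem \ref{thm_np}.(4) these masses tend to that of $4\omega+dd^cW$. By Theorem \ref{thm_ddl} there are positive numbers $\epsilon_k\to0$ and $4\omega$-psh functions $\eta_k$ with
\[(1-\epsilon_k)W+\epsilon_k\eta_k\le W_k .\]
Fix $s\in(0,1)$ and put
\[w_k=(1-\epsilon_k)\bigl((1-s)u+s\psi\bigr)+\epsilon_k\eta_k .\]
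By Lemma \ref{lem_upper}, $w_k\le W_k+C$. For large $k$ we have $(1-\epsilon_k)s\delta\omega\ge\epsilon_k(4\omega-\theta)$, and so
\[\theta+dd^cw_k\ge(1-\epsilon_k)(1-s)\Theta\ge0 .\]
For $j\le k$ the section $G_{\alpha,i,j}^{k!/j}$ lies locally in $\fa_{k!}$. Since $w_k\le W_k+C$, the pull-back of $\theta+dd^cw_k$ to $X_k$ dominates $[D_k]$. Subtracting $[D_k]$ leaves a positive current in $c_1(K_\FF-D_k)$ with the same non-pluripolar mass. By Theorem \ref{thm_np}.(2) and (3),
\[\vol(K_\FF-D_k)\ge(1-\epsilon_k)^n(1-s)^n\int_X\langle\Theta^n\rangle .\]
We let $k\to\infty$ and then $s\to0$.
\end{proof}

\section{Continuity}\label{s_cont}

\begin{theorem}\label{thm_cont}
Let $\sigma$ be admissible. Then $u$ is finite and continuous on $X^\circ\setminus\{\sigma=0\}$. In particular, if $\jvol(\FF)>0$, then the Poincar\'e metric is positive and continuous on a dense Zariski open set.
\end{theorem}

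\begin{proof}
Let $p\in X^\circ$ with $\sigma(p)\ne0$, and choose a flow box $(z,t)$ at $p$. By Theorem \ref{thm_psh} and Corollary \ref{cor_lower}, $\varphi$ is bounded near $p$. Let $p_k\to p$. It suffices to find a subsequence along which $\varphi(p_k)\to\varphi(p)$.

Let $U_T$ be the covering tube over a transversal through $p$. Using $\Pi$, we identify a neighbourhood of $p$ with a neighbourhood of the corresponding point on the section of $U_T$. Let $\Sigma$ and $\Sigma_k$ be the fibres through $p$ and $p_k$. They are discs for large $k$. Choose biholomorphisms $g_k\colon\Sigma_k\to\DD$ with $g_k(p_k)=0$. Then
\begin{equation}\label{eq_deriv}
e^{\varphi(p_k)}=2|\partial_zg_k(p_k)|^2 .
\end{equation}

\medskip
{\bf Step 1.} {\it The maps $g_k$ converge to an embedding $g\colon\Sigma\to\DD$.}

Cover $\Sigma$ by countably many product charts for the submersion $U_T\to T$. By Montel's theorem and a diagonal argument, after passing to a subsequence, there is a holomorphic function $g$ on $\Sigma$ such that $g_k(x_k)\to g(x)$ whenever $x_k\in\Sigma_k$ converges to $x\in\Sigma$. By \eqref{eq_deriv}, $\partial_zg(p)\ne0$. So $g$ is not constant, and it takes its values in $\DD$.

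If $g(x)=g(y)$ with $x\ne y$, then by Hurwitz's theorem $g_k$ would take this value in disjoint neighbourhoods of $x$ and $y$ for large $k$. Hence $g$ is injective.

\medskip
{\bf Step 2.} {\it The map $\Pi\circ g^{-1}$ extends to a holomorphic map $f\colon\DD\to X$.}

Let $f_k\colon\DD\to X$ be the holomorphic map induced by $\Pi\circ g_k^{-1}$. Outside the discrete set $f_k^{-1}(S)$, Corollary \ref{cor_lower} gives
\[N_{f_k}(\zeta)\le C\|f_k'(\zeta)\|_P^m\le C(1-|\zeta|^2)^{-m}.\]
Therefore $\log N_{f_k}$ extends to a subharmonic function on $\DD$, and $dd^c\log N_{f_k}^2\ge f_k^*\omega$ still holds. Since $\sigma(p)\neq0$ and $\varphi(p_k)$ is bounded above, \eqref{eq_deriv} shows that $N_{f_k}(0)$ is bounded away from zero.

By \eqref{eq_jensen}, the areas of the $f_k$ are bounded on every compact subset of $\DD$. By Lemma \ref{lem_discs} we may assume that $f_k$ converges, outside a closed discrete set $B$, to a holomorphic map $f\colon\DD\to X$. Let $x\in\Sigma\setminus I$ with $g(x)\notin B$, and let $x_k\in\Sigma_k$ converge to $x$. Then
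\[f(g(x))=\lim f_k(g_k(x_k))=\lim\Pi(x_k)=\Pi(x).\]
Hence $f\circ g=\Pi|_\Sigma$. In particular $f$ is non-constant, it is tangent to $\FF$, and its image is not contained in $S$.

\medskip
{\bf Step 3.} {\it The map $g$ is surjective.}

The set $E=f^{-1}(S)\cup\{f'=0\}$ is closed and discrete in $\DD$. Let $\zeta\in\DD\setminus E$ lie in the closure of $g(\Sigma)$. Choose a disc $\Delta\subset\DD\setminus E$ about $\zeta$ which $f$ embeds in a plaque, and a point $x\in\Sigma$ with $g(x)\in\Delta$.

The plaque contains $\Pi(x)$, so it lies in $L_p^\circ$. Over $L_p^\circ$ the map $\Pi|_\Sigma$ is a covering. Thus $f|_\Delta$ lifts to a holomorphic map $s\colon\Delta\to\Sigma$ with $s(g(x))=x$. We have $f\circ g\circ s=f$. As $f$ is injective on $\Delta$, the map $g\circ s$ is the identity near $g(x)$, and hence on all of $\Delta$. So $\zeta\in g(\Sigma)$.

We have shown that $g(\Sigma)\setminus E$ is closed in the connected set $\DD\setminus E$. It is also open and non-empty, so $g(\Sigma)\supset\DD\setminus E$. But $g(\Sigma)$ is simply connected, so it has no punctures, and $g(\Sigma)=\DD$.

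\medskip
Thus $g$ is a uniformisation of $\Sigma$ with $g(p)=0$, and
\[e^{\varphi(p)}=2|\partial_zg(p)|^2=\lim e^{\varphi(p_k)}.\qedhere\]
\end{proof}

\begin{corollary}\label{cor_cont}
If $\FF$ is log canonical and $K_\FF$ is big, then the Poincar\'e metric is positive and continuous on a dense Zariski open set.
\end{corollary}

\begin{proof}
Combine Theorems \ref{thm_lc} and \ref{thm_cont}.
\end{proof}

\section{Foliated surfaces}\label{s_surfaces}

In this section $n=2$, so that $S$ is finite, and $\FF$ has a hyperbolic leaf. In a flow box we put $dV=i\,dz\wedge d\bar z\wedge i\,dt\wedge d\bar t$, and we identify locally integrable functions with measures by means of $dV$.

\subsection{Absolute continuity}

\begin{lemma}\label{lem_cutoff}
There are smooth functions $\chi_j\ge0$ with compact support in $X^\circ$, which increase to $1$ on $X^\circ$, such that $\int_Xdd^c\chi_j\wedge\Gamma\to0$ for every $(1,1)$-current $\Gamma$ with $0\le\Gamma\le\Theta$.
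\end{lemma}

\begin{proof}
Let $\lambda\le0$ be an $\omega$-psh function which is smooth on $X^\circ$ and equal to $-\infty$ on $S$. Let $\kappa$ be a smooth convex non-decreasing function with $\kappa=0$ on $(-\infty,-1]$ and $\kappa(0)=1$. Put $\chi_j=\kappa(\lambda/j)$ and $\epsilon_j=\kappa'(0)/j$. Then $dd^c\chi_j+\epsilon_j\omega\ge0$. Since $\Theta$ is closed,
\[0\le\int_X(dd^c\chi_j+\epsilon_j\omega)\wedge\Gamma\le\int_X(dd^c\chi_j+\epsilon_j\omega)\wedge\Theta=\epsilon_j\int_X\omega\wedge\Theta .\]
The lemma follows.
\end{proof}

\begin{theorem}\label{thm_ac}
The current $\Theta_s$ is carried by the union of the parabolic leaves. If $\jvol(\FF)>0$, then it is the current of integration along an effective $\mathbb R$-divisor.
\end{theorem}

\begin{proof}
We work in a relatively compact flow box. Almost every plaque is hyperbolic, so \eqref{eq_liouville} holds in the sense of distributions. In particular, the measure $\varphi_{z\bar z}$ is absolutely continuous. By the Cauchy--Schwarz inequality for positive currents, so is $\varphi_{t\bar z}$. Writing $\nu=\varphi_{t\bar t}$, we get
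\[\Theta_s=\frac{i}{2\pi}\,\nu_s\,dt\wedge d\bar t .\]
We apply $\partial_t\partial_{\bar t}$ to \eqref{eq_liouville}. By Lemma \ref{lem_chain},
\begin{equation}\label{eq_nu}
\partial_z\partial_{\bar z}\nu=e^\varphi\nu+e^\varphi|\varphi_t|^2,
\end{equation}
where the last term is an integrable function.

Let $\gamma$ be the sum of the Lebesgue measure of the $t$-disc and the projection of $\nu$ to it. Disintegrate $\nu=\int\nu_t\,d\gamma(t)$, and do the same for the right hand side of \eqref{eq_nu}. Testing against products of a function of $z$ and a function of $t$, we see that \eqref{eq_nu} holds on $\gamma$-almost every plaque. There $\partial_z\partial_{\bar z}\nu_t\ge0$, so $\nu_t$ is given by a subharmonic function and is absolutely continuous.

Let $E$ be a Borel set of Lebesgue measure zero which carries the singular part of $\gamma$. By the previous paragraph, $\nu_s$ is the restriction of $\nu$ to $\{t\in E\}$. Restricting \eqref{eq_nu} to this set and to its complement gives
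\begin{equation}\label{eq_split}
\partial_z\partial_{\bar z}\nu_s=e^\varphi\nu_s,\qquad
\partial_z\partial_{\bar z}\nu_{ac}=e^\varphi\bigl(\nu_{ac}+|\varphi_t|^2\bigr).
\end{equation}

The measures $e^\varphi\nu_s$ glue to a positive measure $\rho$ on $X^\circ$. By \eqref{eq_split} and a partition of unity,
\[\int_X\chi_j\,d\rho=4\pi^2\int_Xdd^c\chi_j\wedge\Theta_s .\]
The right hand side tends to zero by Lemma \ref{lem_cutoff}, so $\rho=0$. Thus $\varphi=-\infty$ almost everywhere with respect to $\nu_s$. Since $\Theta$ has no mass on the finite set $S$, the first claim follows.

If $\jvol(\FF)>0$, then by Corollary \ref{cor_lower} the parabolic leaves lie in an algebraic curve $Z$. So $\Theta_s$ is the restriction of $\Theta$ to $Z$, which is an effective $\mathbb R$-divisor by Siu's decomposition.
\end{proof}

\subsection{The Weil--Petersson measure}
In a flow box put $a=\varphi_t$, $b=\varphi_{t\bar z}$ and $s=\nu_{ac}$. These are locally integrable functions. By \eqref{eq_liouville}, \eqref{eq_split} and Fubini's theorem, on almost every plaque we have
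\begin{equation}\label{eq_system}
b=a_{\bar z},\qquad b_z=e^\varphi a,\qquad s_{z\bar z}=e^\varphi(s+|a|^2).
\end{equation}
Since $\varphi$ is smooth on a hyperbolic plaque, elliptic regularity shows that $a$, $b$ and $s$ are smooth on almost every plaque.

The vector field $\partial_t-e^{-\varphi}b\,\partial_z$ is the lift of $\partial_t$ which is $\Theta_{ac}$-orthogonal to the leaves. Its $\bar\partial$ along the leaves has coefficient
\[\mu=-\partial_{\bar z}(e^{-\varphi}b).\]
Thus $\mu\,d\bar z\otimes\partial_z\otimes dt$ does not depend on the flow box. Neither does the measure
\[\WP=|\mu|^2e^\varphi\,dV,\]
which we extend by zero to $X$.

\begin{theorem}\label{thm_wp}
We have $\displaystyle\jvol(\FF)=\int_X\Theta_{ac}^2=\frac1{2\pi^2}\WP(X)$.
\end{theorem}

\begin{proof}
{\bf Step 1.} {\it We prove the first equality.}

If $\jvol(\FF)=0$, it follows from Theorems \ref{thm_mass} and \ref{thm_np}.(5). Otherwise let $\Omega\subset X^\circ$ be a dense Zariski open set on which $u$ is finite and continuous.

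In a flow box in $\Omega$, the function $\varphi_{z\bar z}=e^\varphi$ is continuous. By Theorem \ref{thm_ac}, $\varphi_{t\bar t}=s$ is locally integrable. Since $|b|^2\le e^\varphi s$, the function $\varphi_{t\bar z}$ is locally square integrable. So the determinants of the complex Hessians of the mollifications of $\varphi$ converge to $e^\varphi s-|b|^2$ in $L^1_{\rm loc}$. Hence $\langle\Theta^2\rangle=\Theta_{ac}^2$ on $\Omega$. Neither measure charges $X\setminus\Omega$, and we conclude by Theorem \ref{thm_mass}.

\medskip
{\bf Step 2.} {\it Put $Q=e^{-\varphi}|b|^2$ and $c=s-Q$. We show that, on almost every plaque,}
\begin{equation}\label{eq_schumacher}
c_{z\bar z}=e^\varphi(c-|\mu|^2).
\end{equation}

We have $e^\varphi\mu=\varphi_{\bar z}b-b_{\bar z}$. By \eqref{eq_liouville} and \eqref{eq_system}, its $z$-derivative is
\[e^\varphi b+\varphi_{\bar z}e^\varphi a-(e^\varphi a)_{\bar z}=0,\]
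so $\mu_z=-\varphi_z\mu$. Next, $Q_{\bar z}=-\mu\bar b+b\bar a$. Differentiating in $z$,
\[Q_{z\bar z}=\mu(\varphi_z\bar b-\partial_z\bar b)+e^\varphi|a|^2+|b|^2=e^\varphi\bigl(|\mu|^2+|a|^2+Q\bigr).\]
Subtracting this from the last equation in \eqref{eq_system} gives \eqref{eq_schumacher}.

\medskip
{\bf Step 3.} {\it We integrate.}

The form $\Gamma=\frac i{2\pi}c\,dt\wedge d\bar t$ is the quotient metric induced by $\Theta_{ac}$ on the normal bundle of $\FF$. It is therefore globally defined, and $0\le\Gamma\le\Theta$. Moreover, $\Theta_{ac}^2=\frac1{2\pi^2}e^\varphi c\,dV$.

We multiply \eqref{eq_schumacher} by a non-negative test function, integrate by parts on each plaque, and then integrate in $t$. This is legitimate because $c$ is locally integrable and $|\mu|^2\ge0$. Using a partition of unity we obtain
\[2\int_Xdd^c\chi_j\wedge\Gamma=\int_X\chi_j\,\Theta_{ac}^2-\frac1{2\pi^2}\int_X\chi_j\,d\WP .\]
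The second equality follows from Lemma \ref{lem_cutoff} and monotone convergence.
\end{proof}

\section{Examples}

\begin{example}\label{ex_nonlc}
For $d\ge2$ the vector field $\partial_x+x^d\partial_y$ defines a foliation on $\PP^2$ with $K_\FF=\OO(d-1)$. All of its leaves in $\CC^2$ are copies of $\CC$. By Proposition \ref{prop_schwarz} there is no admissible section, so $\jvol(\FF)=0$, although $K_\FF$ is ample. Thus the assumption on the singularities cannot be dropped from Theorem \ref{thm_A} or from Theorem \ref{thm_lc}.
\end{example}

\begin{example}\label{ex_ends}
Theorem \ref{thm_A} is false for ordinary leaves. Take a foliation of degree at least two on $\PP^2$ with non-degenerate singularities and no algebraic leaf, see \cite{Jou79}. Its Poincar\'e metric is positive and continuous outside the singular locus, \cite{LN00}. Blow up a non-singular point $p$. The new foliation is log canonical and has big canonical bundle.

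The ordinary leaf through $p$ acquires a puncture, which strictly increases its Poincar\'e metric. The other ordinary leaves of the original foliation are unchanged. So the metric of the ordinary leaves is now discontinuous on a Zariski dense set. The puncture is a vanishing end, and filling it in restores continuity.
\end{example}

\begin{example}\label{ex_ball}
Let $Y$ be a smooth compact quotient of the two-dimensional ball, and let $X$ be the threefold of tangent directions of $Y$. The lifts of the complex geodesics form a non-singular foliation with ample canonical bundle, cf. \cite{DG23}.

The leaves are uniformised by round discs in a holomorphic family of projective lines. So the Schwarzian derivative $q=\varphi_{zz}-\frac12\varphi_z^2$ of the uniformising coordinate is holomorphic on each flow box. For any transverse coordinate $t$ we have $e^\varphi\mu=-\partial_t\bar q=0$. Hence in dimension three the volume can be positive while the Beltrami differential vanishes identically.
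\end{example}

\appendix

\section{Results from pluripotential theory}\label{app}

Let $\alpha$ be a smooth closed real $(1,1)$-form on a compact K\"ahler manifold of dimension $n$. For an $\alpha$-psh function $w$ we write $M(w)=\int\langle(\alpha+dd^cw)^n\rangle$ for the mass of the non-pluripolar product of \cite{BEGZ10}. This product charges no pluripolar set, and it agrees with the Bedford--Taylor product, \cite{BT82}, wherever $w$ is locally bounded.

\begin{theorem}[\cite{BT82,Bou02,BEGZ10,WN19}]\label{thm_np}
Let $w,w',w_k$ be $\alpha$-psh, and let $T,T'$ be closed positive $(1,1)$-currents.
\begin{enumerate}
\item If $w\le w'+C$, then $M(w)\le M(w')$.
\item If $T\le T'$, then $\langle T^n\rangle\le\langle T'^n\rangle$.
\item If $T\in c_1(L)$ for a $\mathbb Q$-divisor $L$, then $\int\langle T^n\rangle\le\vol(L)$.
\item If $w_k$ increases almost everywhere to $w$, and $w_1$ is locally bounded on a dense Zariski open set, then $M(w_k)\to M(w)$.
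\item $T_{ac}^n\le\langle T^n\rangle$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Lemma 4.3]{DDL21}}]\label{thm_ddl}
Let $w\le w'$ be $\alpha$-psh with $M(w)>0$. Suppose that
\[\Bigl(1-\frac{M(w)}{M(w')}\Bigr)^{1/n}<\epsilon<1 .\]
Then there is an $\alpha$-psh function $\eta$ such that $(1-\epsilon)w'+\epsilon\eta\le w$.
\end{theorem}

\begin{lemma}\label{lem_chain}
Let $\varphi\not\equiv-\infty$ be psh on a domain in $\CC^n$. Then the form $e^\varphi\,i\partial\varphi\wedge\bar\partial\varphi$, defined almost everywhere, is locally integrable, and
\[i\partial\bar\partial e^\varphi=e^\varphi\,i\partial\bar\partial\varphi+e^\varphi\,i\partial\varphi\wedge\bar\partial\varphi .\]
\end{lemma}

\begin{proof}
Suppose first that $\varphi$ is locally bounded. Then $\varphi\in W^{1,2}_{\rm loc}$, and the formula follows by mollification from the monotone convergence theorem of \cite{BT82}.

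In general we apply this to $\varphi_j=\max(\varphi,-j)$. By plurifine locality, \cite{BT87,BEGZ10}, the currents $i\partial\bar\partial\varphi_j$ and $i\partial\bar\partial\varphi$ agree on $\{\varphi>-j\}$. On the complement of this set, $e^{\varphi_j}i\partial\bar\partial\varphi_j$ has local mass $O(e^{-j})$, and $\partial\varphi_j=0$ almost everywhere. We conclude by monotone convergence.
\end{proof}

\end{document}
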